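\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Hy{\mathbb{H}}
\newcommand\QF{\mathcal{QF}}
\newcommand\F{\mathcal F}
\newcommand\Cu{\mathcal C}
\newcommand\one{\mathbf 1}
\newcommand\dist{\operatorname{dist}}

\begin{document}
\title[Critical Points of Hausdorff Dimension]
{Expansive Motions of Circle Necklaces and the Critical Points of Hausdorff
Dimension for Quasi-Fuchsian Reflection Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical points of the Hausdorff dimension of the limit set
on the quasi-Fuchsian space of every Fuchsian reflection group of finite
covolume: they are exactly the Fuchsian groups. The whole space retracts onto
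the Fuchsian locus along paths on which the dimension strictly decreases, so
all nonempty sublevel sets are contractible. In the cocompact case, each
non-Fuchsian point is also the linear part of a proper affine action on
$\mathfrak{sl}(2,\C)$. No closeness to the Fuchsian locus is assumed. The main
step uses the carpenter's rule theorem to increase the inversive distances of
all nonadjacent generating circles at once. An integral formula with
nonnegative integrand then turns this increase into a bound for the
Poincar\'e series.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This paper concerns the Hausdorff dimension $\delta$ of the limit set of a
quasi-Fuchsian group, regarded as a function of the group. The limit set is a
Jordan curve, so $\delta\ge1$, and the Fuchsian groups, for which $\delta=1$,
are critical points. The problem is to decide whether there are any others. We
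shall solve it for groups generated by reflections.

We first recall what is known for the quasi-Fuchsian space $\QF(S)$ of a
closed surface $S$. Bowen \cite{Bowen} proved that $\delta=1$ only on the
Fuchsian locus, and Ruelle \cite{Ruelle} proved that $\delta$ is real
analytic; for surfaces with cusps see \cite{BCK}. The Hessian at Fuchsian
points is described in \cite{BT} and \cite{McM-WP}, and Bridgeman
\cite{Bridgeman} showed that $\delta$ has no local maximum. The work closest to
ours is that of Bridgeman, Canary and Sambarino \cite{BCS}. Using bending
deformations, they find a neighborhood of the Fuchsian locus which contains no
other critical point. They also find a smaller neighborhood in which every
non-Fuchsian representation is the linear part of a proper affine action on
$\mathfrak{sl}(2,\C)$. The related question of local minimality at round limit
sets is studied in \cite{DSV}.

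Our results hold on an entire deformation space. Let $W$ be generated by the
reflections in the sides of a hyperbolic Coxeter $n$-gon of finite area, with
ideal vertices allowed. A quasi-Fuchsian deformation of $W$ is generated by the
inversions in a closed necklace of $n$ circles, and these deformations form a
manifold $\QF(W)$ of dimension $2n-6$. We shall prove that $\delta$ has no
non-Fuchsian critical point on $\QF(W)$, however the necklace winds or spirals,
and that the sublevel sets of $\delta$ are contractible. For compact polygons
we obtain proper affine actions at all non-Fuchsian points. Passing to
subgroups of finite index gives noncritical points and proper actions for
closed surfaces of every genus $g\ge2$. The reflections are essential to the
proof, and we make no claim about the remaining points of $\QF(S)$.

The method has two parts. The first is to find a deformation which preserves
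the angles between adjacent circles and increases the inversive distance of
every nonadjacent pair. This means solving $n(n-3)/2$ strict linear
inequalities in $2n-6$ unknowns. The centers of the circles are the vertices of
a simple polygon. If it is not convex, we keep the radii fixed and apply the
carpenter's rule theorem of Connelly, Demaine and Rote \cite{CDR}. If it is
convex, we unbend the necklace along the edges of an auxiliary polytope. The
latter step is in the spirit of \cite{BCS} and of Connelly's work on convex
polygons braced by struts \cite{Connelly}.

The second part is a positivity argument. Orbit points are nonnegative
combinations of the normals to the mirrors, and this lets us write the
derivative of an orbit distance as a sum of nonnegative terms. The idea that
lengths in a Coxeter group are monotone in the entries of the Gram matrix
appears in \cite{McM-Cox}. Danciger, Gu\'eritaud and Kassel \cite{DGK} used it
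to construct proper affine actions of right-angled Coxeter groups. In their
setting the dimension of the representation is the number of generators, so
the entries can be varied freely. Here the Gram matrix must keep rank at most
four, which is why the first part is needed.

Section~\ref{sec:prelim} fixes notation and recalls the classical facts which
we use. Section~\ref{sec:results} states the theorems and gives examples; the
proofs occupy Sections~\ref{sec:exist}--\ref{sec:retract}. We construct the
deformations in Section~\ref{sec:exist}. In Section~\ref{sec:deriv} we estimate
derivatives of orbit distances, and in Section~\ref{sec:cusps} we supply the
extra argument needed when there are cusps. The estimate for $\delta$ is proved
in Section~\ref{sec:decay}, and the retraction is constructed in
Section~\ref{sec:retract}.

\section{Preliminaries}
\label{sec:prelim}

Since triangle groups are rigid, we fix $n\ge4$. Indices are read modulo $n$,
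and $\{i,j\}$ is called a \emph{diagonal} if $j\notin\{i-1,i,i+1\}$. Every
index belongs to a diagonal, and every set of three indices contains one. Fix
$m_i\in\{2,3,\dots,\infty\}$ with $\sum_i1/m_i<n-2$, and let
\begin{equation*}
W=\langle s_1,\dots,s_n \mid s_i^2=1,\ (s_is_{i+1})^{m_i}=1
\text{ if } m_i<\infty\rangle .
\end{equation*}

Let $V=\R^4$, with Euclidean norm $\|\cdot\|$ and Lorentz form
$[x,y]=x_0y_0-x_1y_1-x_2y_2-x_3y_3$. A vector $x$ is \emph{future} if
$[x,x]\ge0$ and $x_0>0$. Hyperbolic space $\Hy^3$ consists of the future
vectors with $[x,x]=1$, and $\cosh\dist(x,y)=[x,y]$. The Riemann sphere is the
set of future null rays.

For $v=(v_1,\dots,v_n)\in V^n$, write $a_{ij}=[v_i,v_j]$, $A=(a_{ij})$ and
$o=\sum_iv_i$. We call $v$ a \emph{necklace} if the following hold.

\smallskip
\noindent (H2.1) $a_{ii}=-1$ and $a_{i,i+1}=\cos(\pi/m_i)$ for all $i$.

\noindent (H2.2) $a_{ij}>1$ for every diagonal $\{i,j\}$.

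\noindent (H2.3) The vector $o$ is future.
\smallskip

\noindent The first two conditions give
\begin{equation}
\label{kappa}
\kappa_i:=[o,v_i]=\sum_ja_{ij}>0,\qquad \nu^2:=[o,o]=\sum_i\kappa_i>0,
\end{equation}
so (H2.3) only fixes a sign. We take $\nu>0$ and put $\hat o=o/\nu\in\Hy^3$.

Let $D_i$ be the closed disk of rays $\xi$ with $[\xi,v_i]\le0$. The hypotheses
say that $D_i$ and $D_{i+1}$ meet at exterior angle $\pi/m_i$, and that $D_i$
and $D_j$ are disjoint for every diagonal. Define
\begin{equation*}
\rho(s_i)x=x+2[x,v_i]v_i,\qquad
P=\{x\in\Hy^3 : [x,v_i]\ge0 \text{ for all } i\}.
\end{equation*}
By \eqref{kappa}, $\hat o$ is interior to $P$. We usually write $wx$ for
$\rho(w)x$, and we set
\begin{equation*}
d_w=\dist(\hat o,w\hat o),\qquad \Phi_w=[o,wo]=\nu^2\cosh d_w .
\end{equation*}
The translation length of $\rho(w)$ is
$\ell_w=\lim_{k\to\infty}k^{-1}\log\Phi_{w^k}$.

\begin{thm}
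\label{thm:classical}
(See \cite{Vinberg}, \cite{Marden} and \cite{Sullivan}.) For each necklace $v$,
$\rho$ is a faithful discrete representation of $W$, and the polyhedra $wP$,
$w\in W$, form a locally finite tiling of $\Hy^3$. These representations are
exactly the quasiconformal deformations of the Fuchsian reflection group $W$.
The limit set is a Jordan curve, and its Hausdorff dimension is
\begin{equation}
\label{delta}
\delta(v)=\inf\Big\{s>0:\sum_{w\in W}\Phi_w^{-s}<\infty\Big\}\ge1 .
\end{equation}
\end{thm}

We recall the reason for the second assertion. A conjugating homeomorphism
carries mirrors to mirrors, and hence a necklace to a necklace. Conversely, the
complement of a necklace consists of two polygons. Quasiconformal maps between
corresponding polygons extend by reflection to the domains of discontinuity,
and then to the sphere by Marden's isomorphism theorem.

Let $\QF(W)$ be the set of necklaces modulo $G=SO_0(1,3)\cong PSL(2,\C)$.

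\begin{lem}
\label{lem:manifold}
Any three vectors of a necklace are linearly independent. The necklaces form a
submanifold of $V^n$, and $\QF(W)$ is a manifold of dimension $2n-6$.
\end{lem}
\begin{proof}
The Gram determinant of three of the $v_i$ is $-1+a^2+b^2+c^2+2abc$, where
$a,b,c\ge0$ are the off-diagonal entries. One of these exceeds $1$, so the
determinant is positive. In a linear relation among the differentials of the
$2n$ constraints (H2.1), the coefficient of $dv_i$ is a combination of
$v_{i-1},v_i,v_{i+1}$. The relation is therefore trivial, and the necklaces form
a submanifold of dimension $2n$. The action of $G$ is free, since
$v_1,v_2,v_3$ span a nondegenerate hyperplane. It is proper, since
$v\mapsto\hat o$ is equivariant.
\end{proof}

A necklace is \emph{Fuchsian} if its vectors span only a hyperplane, or
equivalently if $A$ has rank three. Such a necklace is determined modulo $G$ by
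$A$. The Fuchsian locus $\F\subset\QF(W)$ is closed. It is the Teichm\"uller
space of the polygon and is homeomorphic to $\R^{n-3}$.

Dots will denote derivatives along a path of necklaces. A tangent vector is
\emph{expansive} if $\dot a_{ij}>0$ for every diagonal; the other entries of
$\dot A$ vanish by (H2.1). A smooth path is expansive if all of its tangent
vectors are.

\section{Main results and examples}
\label{sec:results}

\subsection{The theorems}
The following three statements will be proved in the later sections.

\begin{thm}
\label{thm:main}
Let $v$ be a non-Fuchsian necklace. There exist an expansive path $v(t)$,
$0\le t\le t_1$, with $t_1>0$ and $v(0)=v$, and a number $\epsilon>0$, such that
\begin{equation*}
\delta(v(t))\le e^{-\epsilon t}\delta(v),\qquad 0\le t\le t_1 .
\end{equation*}
Consequently the set of critical points of $\delta$ on $\QF(W)$ is exactly $\F$.
\end{thm}

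\begin{thm}
\label{thm:retract}
There is a strong deformation retraction of $\QF(W)$ onto $\F$ along whose
paths every $\ell_w$ is nondecreasing, and $\delta$ is strictly decreasing until
$\F$ is reached. In particular, $\{\delta<s\}$ and $\{\delta\le s\}$ are
contractible for every $s>1$.
\end{thm}

\begin{thm}
\label{thm:affine}
Assume that all $m_i$ are finite, and let $v$ be a non-Fuchsian necklace. There
exist an expansive path starting at $v$ and a number $\epsilon>0$ such that
$\ell_w(t)\ge e^{\epsilon t}\ell_w(0)$ along the path, for all $w\in W$.
Furthermore, with $\rho$ and $\dot\rho$ evaluated at $t=0$, the affine action
\begin{equation*}
w\cdot X=\rho(w)X\rho(w)^{-1}+\dot\rho(w)\rho(w)^{-1}
\end{equation*}
of $W$ on $\mathfrak{so}(1,3)\cong\mathfrak{sl}(2,\C)$ is properly
discontinuous.
\end{thm}

\subsection{Four tangent circles}
Let $n=4$ and all $m_i=\infty$, and put $a=a_{13}$, $b=a_{24}$. The reverse
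Cauchy--Schwarz inequality for $v_1+v_3$ and $v_2+v_4$ reads
\begin{equation*}
(a-1)(b-1)\le4,
\end{equation*}
with equality exactly on $\F$. Off $\F$, the numbers $a$ and $b$ are local
coordinates, so both can be increased until the hyperbola is reached. For
$n\ge5$ the number of diagonals exceeds the dimension of $\QF(W)$, and this
simple argument is no longer available.

\subsection{Closed surfaces}
Let $\Gamma\subset W$ be a torsion-free, orientation-preserving subgroup of
finite index, so that $\Gamma$ is the fundamental group of a surface $S$. The
groups $\rho(\Gamma)$ and $\rho(W)$ have the same limit set. Restricting the
deformations above to $\Gamma$ gives the following.

\begin{cor}
\label{cor:surface}
For every non-Fuchsian necklace, $\rho|_\Gamma$ is not a critical point of
$\delta$ on $\QF(S)$. If $S$ is closed, then $\operatorname{Ad}\rho|_\Gamma$ is
the linear part of a proper affine action of $\Gamma$ on
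$\mathfrak{sl}(2,\C)$.
\end{cor}

For example, take $n=2g+2$ with $g\ge2$, and all $m_i=2$. Send $s_i$ to the
first or second generator of $(\Z/2)^2$ according to the parity of $i$. The
kernel is the fundamental group of a closed surface of genus $g$, and
Corollary~\ref{cor:surface} applies to a family of dimension $4g-2$.

\section{Existence of expansive deformations}
\label{sec:exist}

We shall use the infinitesimal form of the carpenter's rule theorem.

\begin{thm}
\label{thm:CDR}
(A special case of Theorem 3 of \cite{CDR}.) Let $p_1,\dots,p_n\in\R^2$ be the
consecutive vertices of a simple closed polygon which is not convex, and assume
that no three of them are collinear. There exist $\dot p_1,\dots,\dot p_n\in\R^2$
such that $(\dot p_i-\dot p_j)\cdot(p_i-p_j)$ is zero when $j=i+1$ and is
positive for every diagonal $\{i,j\}$.
\end{thm}

Let $v$ be a necklace. The disjoint disks $D_2$ and $D_n$ cannot cover the
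circle $\partial D_1$, and the other disks do not meet it. Hence the complement
of $\bigcup_iD_i$ is a nonempty open set. By Lemma~\ref{lem:manifold}, it
contains a null ray $\xi$ which lies in the span of no three of the $v_i$. We
send $\xi$ to $\infty$, so that $D_i$ becomes a Euclidean disk with center $p_i$
and radius $r_i$. In suitable linear coordinates on $V$ we then have
$\xi=(0,0,0,1)$ and
\begin{equation}
\label{euclid}
v_i=\frac1{r_i}\big(p_i,\,1,\,|p_i|^2-r_i^2\big),\qquad
a_{ij}=\frac{|p_i-p_j|^2-r_i^2-r_j^2}{2r_ir_j}.
\end{equation}
By the choice of $\xi$, no three centers are collinear.

\begin{lem}
\label{lem:simple}
The closed polygon $p_1p_2\cdots p_n$ is simple.
\end{lem}
\begin{proof}
Let $f_i(p)=|p-p_i|^2-r_i^2$. For $j\ne i$, the function $f_j-f_i$ is affine,
and its value at $p_i$ is $2r_i^2+2r_ir_ja_{ij}>0$. Thus $f_i=f_{i+1}$ at some
point $p^*$ of the edge $[p_i,p_{i+1}]$. This edge is covered by
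$D_i\cup D_{i+1}$, so the common value is at most $0$, and
$p^*\in D_i\cap D_{i+1}$.

Every other index $j$ forms a diagonal with $i$ or with $i+1$, so $f_j(p^*)>0$.
It follows that $f_j>f_i$ on $[p_i,p^*]$ and $f_j>f_{i+1}$ on $[p^*,p_{i+1}]$.
On the whole edge, therefore, $\min_jf_j$ is attained only at indices in
$\{i,i+1\}$. Hence edges with no common vertex are disjoint. Consecutive edges
are not collinear, so they meet only at their common vertex.
\end{proof}

\begin{thm}
\label{thm:expansive}
Every non-Fuchsian necklace has an expansive tangent vector, and hence is the
initial point of an expansive path.
\end{thm}
\begin{proof}
Suppose first that the polygon of centers is not convex. Keep the radii fixed
and give the centers the velocities of Theorem~\ref{thm:CDR}. By
\eqref{euclid}, this is an expansive tangent vector.

Now suppose that the polygon is convex. Let $\Pi\subset\R^3$ be the convex hull
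of the points $\tilde p_i=(p_i,|p_i|^2-r_i^2)$. Since the $v_i$ span $V$, $\Pi$
has nonempty interior. Consider an edge $[\tilde p_k,\tilde p_l]$ of $\Pi$ for
which $\{k,l\}$ is a diagonal. The other indices form two arcs $I$ and $J$ of
the cycle, whose centers lie on opposite sides of the line $p_kp_l$.

There are two planes through this edge to consider: a supporting plane which
meets $\Pi$ only in the edge, and the vertical plane. By \eqref{euclid}, they
give linear functionals $f$ and $g$ on $V$ which vanish at $v_k$ and $v_l$ and
satisfy
\begin{equation*}
f(v_i)>0\ \ (i\in I\cup J),\qquad g(v_i)>0\ \ (i\in I),\qquad
g(v_j)<0\ \ (j\in J).
\end{equation*}
Define a linear map $X$ by $[Xx,y]=g(x)f(y)-f(x)g(y)$. Set $\dot v_i=Xv_i$ for
$i\in I$, and $\dot v_i=0$ otherwise. Then
\begin{equation*}
\dot a_{ij}=g(v_i)f(v_j)-f(v_i)g(v_j)>0,\qquad i\in I,\ j\in J.
\end{equation*}
For all other unordered pairs $\dot a_{ij}=0$, because $X$ is skew and $f,g$
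vanish at $v_k,v_l$. Thus $\dot v$ is a tangent vector which increases $a_{ij}$
for the diagonals crossing $p_kp_l$ and leaves the other entries stationary.

It remains to see that every diagonal $p_ip_j$ crosses the projection of some
such edge. The upper and lower boundaries of $\Pi$ are the graphs of piecewise
affine functions $h_+\ge h_-$ on the polygon. They agree at $p_i$ and $p_j$, and
$h_+>h_-$ in the interior of the polygon. So at least one of them is not affine
on $[p_i,p_j]$, and the segment crosses the projection of an edge of its graph.
The sum of the tangent vectors belonging to all these edges is therefore
expansive.

The last assertion follows from Lemma~\ref{lem:manifold}, since expansiveness
is an open condition.
\end{proof}

\section{Estimates for derivatives of orbit distances}
\label{sec:deriv}

In this section and the next two, we assume the following.

\smallskip
\noindent (H5.1) $v(t)$, $0\le t\le t_1$, is an expansive path of necklaces.
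\smallskip

\noindent We suppress $t$ in the notation. The letters $c$ and $C$ denote
positive constants which may change from line to line. They depend on the path,
but not on $t$ or on $w\in W$. For instance, $c\|\xi\|\le[\xi,o]\le C\|\xi\|$ for
all future $\xi$.

Fix $t$ and $w\ne1$, put $d=d_w$, and let $x(\tau)$, $0\le\tau\le d$, be the
unit speed geodesic from $\hat o$ to $w\hat o$. There exist a word
$w=s_{i_1}\cdots s_{i_N}$ and times
$0=\tau_0<\tau_1\le\dots\le\tau_N<\tau_{N+1}=d$ with the following properties,
where $u_k=s_{i_1}\cdots s_{i_k}$ and $u_0=1$:
\begin{gather}
\label{gallery}
x([\tau_k,\tau_{k+1}])\subset u_kP\quad(0\le k\le N),\qquad
[x(\tau_k),u_{k-1}v_{i_k}]=0\quad(1\le k\le N),\\
\label{signs}
\alpha_k:=[o,u_{k-1}v_{i_k}]>0,\qquad \beta_k:=-[wo,u_{k-1}v_{i_k}]>0 .
\end{gather}
Indeed, if the geodesic meets no edge of the tiling, we list the faces which it
crosses. Otherwise we perturb its endpoint, and pass to the limit along a
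sequence of perturbations which all give the same word. The inequalities remain
strict because $\hat o$ and $w\hat o$ lie on no mirror. Since
$[x(\tau),u_{k-1}v_{i_k}]$ is a multiple of $\sinh(\tau_k-\tau)$, we have
\begin{equation}
\label{ratio}
\frac{\alpha_k}{\beta_k}=\gamma(\tau_k),\qquad
\gamma(\tau):=\frac{\sinh\tau}{\sinh(d-\tau)} .
\end{equation}

Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $\R^n$, and let
$\one=\sum_i\mathbf e_i$. Inequalities in $\R^n$ are understood coordinatewise.
For $y\in\R^n$ define
\begin{equation*}
\pi y=\sum_jy_jv_j,\qquad S_iy=y+2(Ay)_i\,\mathbf e_i,\qquad Q(y)=y^T\dot Ay .
\end{equation*}
Then $[\pi y,\pi z]=y^TAz$ and $\pi S_i=\rho(s_i)\pi$. Put $y^N=\one$ and
$y^{k-1}=S_{i_k}y^k$, so that $\pi y^k=u_k^{-1}wo$.

\begin{lem}
\label{lem:formula}
We have $y^0\ge y^1\ge\dots\ge y^N=\one$, and
\begin{equation}
\label{formula}
\dot\Phi_w=\one^T\dot Ay^0+\frac{\sinh d}2\sum_{k=0}^{N-1}
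\int_{\tau_k}^{\tau_{k+1}}\frac{Q(y^k)-Q(\one)}{\sinh^2(d-\tau)}\,d\tau .
\end{equation}
The first term and all the integrands are nonnegative.
\end{lem}
\begin{proof}
Since $u_kv_{i_k}=-u_{k-1}v_{i_k}$, we have
$(Ay^k)_{i_k}=[wo,u_kv_{i_k}]=\beta_k$. Thus
$y^{k-1}=y^k+2\beta_k\mathbf e_{i_k}$. This proves the first assertion, and the
last follows because $\dot A$ has nonnegative entries. As $\dot a_{ii}=0$, we
also get
\begin{equation*}
Q(y^{k-1})-Q(y^k)=4\beta_k(\dot Ay^k)_{i_k}.
\end{equation*}
The identity $\Phi_w=\one^TAS_{i_1}\cdots S_{i_N}\one$ holds, with the same word,
for every necklace. Differentiating it and using \eqref{ratio}, we obtain
\begin{equation*}
\dot\Phi_w-\one^T\dot Ay^0=2\sum_{k=1}^N\alpha_k(\dot Ay^k)_{i_k}
=\frac12\sum_{k=1}^N\gamma(\tau_k)\big(Q(y^{k-1})-Q(y^k)\big).
\end{equation*}
Because $\gamma(0)=0$, summation by parts turns the last sum into
\begin{equation*}
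\sum_{k=0}^{N-1}\big(\gamma(\tau_{k+1})-\gamma(\tau_k)\big)
\big(Q(y^k)-Q(\one)\big).
\end{equation*}
Since $\gamma'(\tau)=\sinh d/\sinh^2(d-\tau)$, this is \eqref{formula}.
\end{proof}

In particular,
\begin{equation}
\label{orbit}
\text{every vector } uo,\ u\in W, \text{ has the form } \pi y
\text{ with } y\ge\one .
\end{equation}

We next bound $Q$ from below. Let $\Cu=\{v_i+v_{i+1}:m_i=\infty\}$. These future
null vectors represent the points of tangency. If $q=v_i+v_{i+1}\in\Cu$, then
\begin{equation}
\label{cusp}
[q,v_i]=[q,v_{i+1}]=0,\qquad [q,v_j]>1\quad(j\ne i,i+1).
\end{equation}
Define
\begin{equation*}
\psi(\xi)=\min_{q\in\Cu\cup\{o\}}[\xi,q],\qquad
\eta(y)=\sum_{\text{diagonals }\{j,k\}}y_jy_k .
\end{equation*}
By (H5.1), $Q(y)\ge c\,\eta(y)$ for $y\ge0$.

\begin{lem}
\label{lem:eta}
If $y\ge0$ and $y^TAy\ge0$, then $\|\pi y\|\,\psi(\pi y)\le C\eta(y)$.
\end{lem}
\begin{proof}
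By homogeneity we may assume that $\max_jy_j=y_i=1$. The left side is then
bounded, so it is enough to consider small $\eta=\eta(y)$. We have $y_j\le\eta$
for $j\notin\{i-1,i,i+1\}$. Reversing the cyclic order if necessary, assume that
$y_{i-1}\le y_{i+1}$. Then $y_{i-1}\le\sqrt\eta$, since $\{i-1,i+1\}$ is a
diagonal. With $a=a_{i,i+1}$ it follows that
\begin{equation*}
0\le y^TAy\le-(1-a^2)-(y_{i+1}-a)^2+C\sqrt\eta .
\end{equation*}
For small $\eta$ this forces $m_i=\infty$ and $y_{i+1}\ge1/2$. Hence
$y_{i-1}\le2\eta$, and \eqref{cusp} gives $[\pi y,v_i+v_{i+1}]\le C\eta$.
\end{proof}

We now fold the geodesic into $P$. For $\tau_k\le\tau\le\tau_{k+1}$ put
$\bar x(\tau)=u_k^{-1}x(\tau)$. By \eqref{gallery} this is a continuous path in
$P$ which begins and ends at $\hat o$. Each $\bar x(\tau)$ is a nonnegative
combination of two orbit points, so by \eqref{orbit} it equals $\pi z$ for some
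$z\ge0$. For $\tau_k<\tau<\tau_{k+1}$, define the future vector
\begin{equation}
\label{zeta}
\zeta(\tau)=\frac{\pi y^k}{\nu\sinh(d-\tau)}
=\coth(d-\tau)\,\bar x(\tau)+\bar x'(\tau),
\end{equation}
where the prime denotes $d/d\tau$. Note that $[\zeta,\bar x]=\coth(d-\tau)\ge1$.

\begin{lem}
\label{lem:core}
For all $\tau$, $\|\bar x(\tau)\|\,\psi(\bar x(\tau))\le C$.
\end{lem}
\begin{proof}
Write $\bar x=\pi z$ with $z\ge0$. Since $\bar x\in P$, we have $Az\ge0$ and
$\sum_jz_j(Az)_j=1$. For a diagonal $\{j,k\}$,
\begin{equation*}
(Az)_j+(Az)_k\ge(a_{jk}-1)(z_j+z_k).
\end{equation*}
Multiplying by $\min(z_j,z_k)$ gives $1\ge(a_{jk}-1)z_jz_k$. Thus
$\eta(z)\le C$, and Lemma~\ref{lem:eta} applies.
\end{proof}

\begin{thm}
\label{thm:deriv}
Assume (H5.1), and put $E_w=\dot\Phi_w/\Phi_w$. Then $E_w\ge0$ for all $w\in W$.
If $d=d_w\ge1$, then
\begin{equation}
\label{Iw}
I_w:=\int_0^{d-1}\|\zeta(\tau)\|\,\psi(\zeta(\tau))\,d\tau\le C(E_w+1).
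\end{equation}
If all $m_i$ are finite, then
\begin{equation}
\label{uniform}
E_w\ge c\log\Phi_w-C,\qquad w\in W.
\end{equation}
\end{thm}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:formula} and, for $w=1$, from
$\Phi_1=\one^TA\one$. To prove \eqref{Iw}, divide \eqref{formula} by
$\Phi_w=\nu^2\cosh d$ and keep only the integrals over $[0,d-1]$. The term
$Q(\one)$ contributes a bounded amount. By Lemma~\ref{lem:eta} and \eqref{zeta},
$Q(y^k)/\sinh^2(d-\tau)\ge c\|\zeta\|\psi(\zeta)$, and \eqref{Iw} follows.

If all $m_i$ are finite, then $\psi(\xi)=[\xi,o]\ge c\|\xi\|$ for future $\xi$.
Lemma~\ref{lem:core} gives $\|\bar x\|\le C$, and then $[\zeta,\bar x]\ge1$ gives
$\|\zeta\|\ge c$. Hence $I_w\ge c(d_w-1)$. Since $|\log\Phi_w-d_w|\le C$, we
obtain \eqref{uniform}; for $d_w<1$ it follows from $E_w\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Take the path given by Theorem~\ref{thm:expansive}. Integrating
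\eqref{uniform}, we find
\begin{equation*}
\log\Phi_w(t)-C/c\ge e^{ct}\big(\log\Phi_w(0)-C/c\big).
\end{equation*}
Replace $w$ by $w^k$, divide by $k$ and let $k\to\infty$. This gives
$\ell_w(t)\ge e^{ct}\ell_w(0)$.

Next suppose that $w\cdot X=X'$, where $X$ and $X'$ lie in a given compact set.
Then $\dot\rho(w)=X'\rho(w)-\rho(w)X$. Since $\|\rho(w)\|\le C\Phi_w$, the
formula
\begin{equation*}
\dot\Phi_w=[\dot o,\rho(w)o]+[o,\rho(w)\dot o]+[o,\dot\rho(w)o]
\end{equation*}
bounds $E_w$ in terms of the compact set. By \eqref{uniform}, $\Phi_w$ is then
bounded, which leaves only finitely many $w$.
\end{proof}

\section{The case of tangent circles}
\label{sec:cusps}

When some $m_i=\infty$, inequality \eqref{uniform} fails for powers of a
parabolic element. The next theorem takes its place. It says that elements with
small $E_w$ are too few to affect an exponent which is at least $1$.

\begin{thm}
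\label{thm:count}
Assume (H5.1), with arbitrary $m_i$. There is a constant $K>0$ such that
\begin{equation}
\label{count}
\sum_{w\in W}\Phi_w^{-3/4}e^{-KE_w}\le C,\qquad 0\le t\le t_1 .
\end{equation}
\end{thm}

For the proof we need three lemmas. We keep the notation of
Section~\ref{sec:deriv} and assume that $d\ge1$.

\begin{lem}
\label{lem:horo}
Let $q=v_i+v_{i+1}\in\Cu$, $\bar x=\bar x(\tau)$ and $\mu=[\bar x,q]$. Then
\begin{equation*}
\bar x=\lambda q+x^*,\qquad\|x^*\|\le C\mu,\qquad|2\lambda\mu-1|\le C\mu^2
\end{equation*}
for some $\lambda\ge0$ and $x^*\in V$.
\end{lem}
\begin{proof}
Write $\bar x=\pi z$ with $z\ge0$. By \eqref{cusp},
\begin{equation*}
\mu=\sum_{j\ne i,i+1}(a_{ij}+a_{i+1,j})z_j\ge\sum_{j\ne i,i+1}z_j .
\end{equation*}
The inequalities $(Az)_i\ge0$ and $(Az)_{i+1}\ge0$ give $|z_i-z_{i+1}|\le\mu$.
Taking $\lambda=z_i$, we get $\|x^*\|\le C\mu$. Finally,
$1=[\bar x,\bar x]=2\lambda\mu+[x^*,x^*]$, because $[q,q]=0$.
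\end{proof}

If $q$ and $q'$ are distinct elements of $\Cu\cup\{o\}$, then $q+q'$ is future
and $[q+q',q+q']\ge c$. Therefore
\begin{equation}
\label{two}
[\xi,q]+[\xi,q']\ge c\|\xi\|\qquad\text{for all future }\xi .
\end{equation}
Let $\mu(\tau)=\min_{q\in\Cu}[\bar x(\tau),q]$, with $\mu=\infty$ if $\Cu$ is
empty, and fix a small constant $\mu_0>0$ with $\mu_0<\mu(0)=\mu(d)$. The
components of $\{\tau:\mu(\tau)<\mu_0\}$ will be called \emph{excursions}.

If $\mu_0$ is small enough, \eqref{two} shows that a single
$q=v_i+v_{i+1}$ attains the minimum throughout the closure of an excursion.
There, by Lemma~\ref{lem:horo} and \eqref{cusp}, we have
$[\bar x,v_j]\ge\lambda-C\mu>0$ for $j\ne i,i+1$. So the only letters whose
crossing times lie in the closure of the excursion are $s_i$ and $s_{i+1}$.
These fix $q$, and hence $\mu(\tau)=[x(\tau),uq]$ for one fixed $u\in W$. Since
$\mu''=\mu$ and $\mu=\mu_0$ at both ends, we have
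\begin{equation}
\label{cosh}
\mu(\tau)=\mu(\tau_*)\cosh(\tau-\tau_*)
\end{equation}
on the excursion, where $\tau_*$ is its midpoint. We call an excursion
\emph{long} if its length is at least $2$.

\begin{lem}
\label{lem:long}
If $\mu_0$ is sufficiently small, the number $M$ of long excursions is at most
$CI_w$.
\end{lem}
\begin{proof}
Consider a long excursion, with vector $q$ and midpoint $\tau_*$. The interval
$[\tau_*-1,\tau_*]$ lies in its closure and in $[0,d-1]$. It suffices to show
that $\|\zeta\|\psi(\zeta)\ge c$ on this interval. By \eqref{cosh},
$-\mu\tanh1\le[\bar x',q]\le0$ there, so
\begin{equation}
\label{zq}
(1-\tanh1)\mu\le[\zeta,q]\le\mu\coth(d-\tau)\le2\mu .
\end{equation}
For small $\mu_0$, Lemma~\ref{lem:horo} gives $\lambda\mu\le3/4$, and hence
\begin{equation*}
[\zeta,x^*]=\coth(d-\tau)-\lambda[\zeta,q]\ge1/4 .
\end{equation*}
As $\|x^*\|\le C\mu$, it follows that $\|\zeta\|\ge c/\mu$. For every other
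$q'\in\Cu\cup\{o\}$, \eqref{two} and \eqref{zq} give
$[\zeta,q']\ge c/\mu-2\mu$. These constants do not depend on $\mu_0$, so the
last quantity is at least $\mu$ when $\mu_0$ is small. Thus
$\psi(\zeta)\ge c\mu$, as required.
\end{proof}

We now fix $\mu_0$ and allow the constants to depend on it. A time is
\emph{thick} if it belongs to no long excursion. At a thick time
$\mu\ge\mu_0/\cosh1$ by \eqref{cosh}, so $\psi(\bar x)\ge c$.
Lemma~\ref{lem:core} then provides a constant $R$ such that
\begin{equation}
\label{thick}
\|\bar x(\tau)\|\le C,\qquad\dist(\bar x(\tau),\hat o)\le R
\qquad\text{for thick }\tau .
\end{equation}

\begin{lem}
\label{lem:thick}
The set of thick times has measure $\theta\le C(I_w+1)$.
\end{lem}
\begin{proof}
Let $T\ge1$ be a large constant. Suppose that $\tau\in(\tau_k,\tau_{k+1})$ is
thick, that $\tau\le d-T$, and that $\|\zeta\|\psi(\zeta)<e^{-2T}$ at $\tau$. We
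claim that $\tau+T$ lies in a long excursion.

By \eqref{thick} and $[\zeta,\bar x]\ge1$, we have $\|\zeta\|\ge c$ and
$[\zeta,o]\ge c$. So, for large $T$, there is $q\in\Cu$ with
$[\zeta,q]\le Ce^{-2T}$. By \eqref{zeta}, $0\le[\bar x+\bar x',q]\le[\zeta,q]$,
and hence also $[\bar x-\bar x',q]\le2[\bar x,q]\le C$. It follows that
\begin{equation*}
[u_k^{-1}x(\tau+T),q]=\tfrac12e^{T}[\bar x+\bar x',q]
+\tfrac12e^{-T}[\bar x-\bar x',q]\le Ce^{-T}.
\end{equation*}
On the other hand, \eqref{orbit} and \eqref{cusp} give
$[u\hat o,q]\ge[\hat o,q]\ge c$ for all $u\in W$. The function $\log[\,\cdot\,,q]$
is a Busemann function, so it is $1$-Lipschitz on $\Hy^3$. Thus $x(\tau+T)$ is at
distance at least $T-C$ from the orbit $W\hat o$. If $T>R+C$, the claim follows
from \eqref{thick}.

Each such $\tau$ therefore lies within distance $T$ to the left of the initial
point of a long excursion. The remaining thick times in $[0,d-T]$ have measure
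at most $e^{2T}I_w$. Hence $\theta\le T+TM+e^{2T}I_w$, and
Lemma~\ref{lem:long} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $\Sigma$ be the union of $\{g\in W:d_g\le2R+1\}$ and the subgroups
$\langle s_i,s_{i+1}\rangle$ with $m_i=\infty$. We first check that
\begin{equation}
\label{Z}
\sum_{g\in\Sigma}e^{-3d_g/4}\le Z
\end{equation}
for a constant $Z\ge1$. The polyhedron $P$ contains a ball of fixed radius about
$\hat o$, so the number of $g$ with $d_g\le2R+1$ is bounded. If $m_i=\infty$ and
we apply $S_i$ and $S_{i+1}$ alternately to $\one$, the successive increments of
the coordinates form an arithmetic progression with difference
$2(\kappa_i+\kappa_{i+1})$. Hence $e^{d_g}\ge cN^2$ for an alternating word $g$
of length $N$, and \eqref{Z} follows.

Let $d_w\ge1$. Cut $[0,d_w]$ at the endpoints of the long excursions, and cut the
complementary intervals into pieces of length at most $1$. This gives thick
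times $0=\sigma_0<\dots<\sigma_L=d_w$. By Lemmas~\ref{lem:long} and
\ref{lem:thick} and by \eqref{Iw}, we can arrange that
\begin{equation}
\label{L}
L=L_w\le\theta+2M+1\le C(E_w+1).
\end{equation}
Let $g_j$ be the product of the letters $s_{i_k}$ with
$\sigma_{j-1}<\tau_k\le\sigma_j$. Then $w=g_1\cdots g_L$, and by \eqref{thick},
$d_{g_j}\le\sigma_j-\sigma_{j-1}+2R$. It follows that $g_j\in\Sigma$ for every
$j$, and that $\sum_jd_{g_j}\le d_w+2RL$.

Put $B=2Ze^{3R/2}$. Since the sequence $(g_1,\dots,g_L)$ determines $w$,
\begin{equation*}
\sum_{d_w\ge1}e^{-3d_w/4}B^{-L_w}
\le\sum_{L\ge1}(2Z)^{-L}\Big(\sum_{g\in\Sigma}e^{-3d_g/4}\Big)^L\le1 .
\end{equation*}
Combining this with \eqref{L} and $\Phi_w\ge ce^{d_w}$, and adding the boundedly
many terms with $d_w<1$, we obtain \eqref{count}.
\end{proof}

\section{Decrease of the Hausdorff dimension}
\label{sec:decay}

We now differentiate the Poincar\'e series while lowering its exponent.

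\begin{thm}
\label{thm:decay}
Assume (H5.1). There is $\epsilon>0$ such that
$\delta(v(t))\le e^{-\epsilon t}\delta(v(0))$ for $0\le t\le t_1$.
\end{thm}
\begin{proof}
Let $\epsilon=1/(20K)$, with $K$ as in Theorem~\ref{thm:count}. Fix
$s_0>\delta(v(0))$ and put $s=s(t)=s_0e^{-\epsilon t}$. Then
\begin{equation*}
\frac d{dt}\Phi_w^{-s}=s\,\Phi_w^{-s}\big(\epsilon\log\Phi_w-E_w\big).
\end{equation*}
If the right side is positive, then $\Phi_w>1$ and
$e^{-KE_w}\ge\Phi_w^{-1/20}$. Using $E_w\ge0$ and
$\log\Phi_w\le10\Phi_w^{1/10}$, we conclude that, as long as $s(t)\ge9/10$,
\begin{equation*}
\frac d{dt}\Phi_w^{-s}\le10s_0\epsilon\,\Phi_w^{-3/4}e^{-KE_w}
\qquad\text{for all }w\in W .
\end{equation*}
Integrate, sum over $w$ and apply \eqref{count}. This gives
\begin{equation*}
\sum_w\Phi_w(t)^{-s(t)}\le\sum_w\Phi_w(0)^{-s_0}+10s_0\epsilon Ct<\infty .
\end{equation*}
By \eqref{delta}, $1\le\delta(v(t))\le s(t)$ as long as $s(t)\ge9/10$. In
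particular, $s(t)$ never falls below $1$ on $[0,t_1]$, so the inequality holds on
the whole interval. Now let $s_0$ decrease to $\delta(v(0))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality follows from Theorems~\ref{thm:expansive} and \ref{thm:decay},
and it shows that no non-Fuchsian point is critical. The points of $\F$ are
minima of $\delta$, and hence are critical.
\end{proof}

\section{Retraction onto the Fuchsian locus}
\label{sec:retract}

To follow an expansive deformation to its end, we must know that it cannot
escape to infinity.

\begin{lem}
\label{lem:compact}
For every $b>1$, the set of points of $\QF(W)$ at which $a_{ij}\ge b$ for all
diagonals is compact.
\end{lem}
\begin{proof}
We first bound $a_{ij}$ from above. For a diagonal $\{i,j\}$, normalize so that
$D_i=\{|z|\le1\}$ and $D_j=\{|z|\ge e^H\}\cup\{\infty\}$, where
$\cosh H=a_{ij}$. The function $\log|z|$ maps each of the other disks to an
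interval. The indices other than $i$ and $j$ form two arcs of the cycle, and the
intervals from either arc cover $[0,H]$. Their endpoints cut $[0,H]$ into at most
$2n$ pieces. Hence two disks $D_k$ and $D_l$, one from each arc, both cross an
annulus centered at $0$ whose radii have ratio $e^{H/2n}$.

Rescale so that these radii are $e^{\pm H/4n}$. In the upper half-space model,
the half-space over each of $D_k$ and $D_l$ contains a geodesic joining the two
boundary circles of the annulus. As $H\to\infty$, all such geodesics pass
arbitrarily close to the point at height $1$ above the origin. But $\{k,l\}$ is a
diagonal, so the two half-spaces are at distance at least
$\operatorname{arccosh}b$. Thus $H$ is bounded.

By \eqref{kappa}, $\nu^2\ge n(b-1)$, so the numbers $[\hat o,v_i]=\kappa_i/\nu$
are bounded. After moving $\hat o$ to $(1,0,0,0)$, the vectors $v_i$ lie in a
bounded set. The conditions imposed on them are closed, which proves the lemma.
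\end{proof}

\begin{lem}
\label{lem:maximal}
If $f,f'\in\F$ and $\ell_w(f')\ge\ell_w(f)$ for all $w\in W$, then $f'=f$.
\end{lem}
\begin{proof}
Theorem 3.1 of \cite{Thurston} states that, of two distinct marked complete
hyperbolic structures of finite area on a surface, each has a closed geodesic
which is strictly longer than the corresponding geodesic of the other. We apply
it to a surface subgroup of finite index in $W$ and take powers. This gives
$\ell_w(f')=\ell_w(f)$ for all $w$. For a diagonal we have
$a_{ij}=\cosh(\ell_{s_is_j}/2)$, so $f$ and $f'$ have the same matrix $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
The functions $a_{ij}$ are defined on $\QF(W)$, and expansiveness is an open,
convex condition on tangent vectors. By Theorem~\ref{thm:expansive} and a
partition of unity, there is a smooth expansive vector field on
$\QF(W)\setminus\F$. We scale it so that $\sum a_{ij}$, taken over the
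diagonals, has derivative $1$.

By Lemma~\ref{lem:compact}, the forward trajectory of a point $v$ stays in a
compact subset of $\QF(W)$. Its maximal time of existence $T(v)$ is therefore
finite, and its accumulation points as $t\to T(v)$ lie in $\F$. Since the
$a_{ij}$ are monotone, these points all have the same matrix $A$, and so they
coincide. Let $F_t(v)$ be the trajectory for $t<T(v)$, and its limit for
$T(v)\le t\le\infty$. For $v\in\F$, put $T(v)=0$ and $F_t(v)=v$.

Compact pieces of a trajectory lift to expansive paths of necklaces. Along
them every $\Phi_w$, and hence every $\ell_w$, is nondecreasing by
Theorem~\ref{thm:deriv}, and $\delta$ is strictly decreasing by
Theorem~\ref{thm:decay}. Both statements extend to $t=T(v)$, because $\ell_w$ is
continuous and $\delta$ takes its minimum value on $\F$.

It remains to prove that $F$ is continuous on $[0,\infty]\times\QF(W)$. We claim
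that each neighborhood $U$ of a point $f\in\F$ contains an open neighborhood $U'$
of $f$ with $F_t(U')\subset U$ for all $t$. If not, there are points $v^k\to f$
and times $t_k$ with $F_{t_k}(v^k)\notin U$. By Lemma~\ref{lem:compact} we may
assume that $F_{t_k}(v^k)\to v'\ne f$. Put $f'=F_\infty(v')$. Then
\begin{equation*}
\ell_w(f)\le\ell_w(v')\le\ell_w(f'),\qquad w\in W .
\end{equation*}
Lemma~\ref{lem:maximal} gives $f'=f$. Hence $v'$ has the same lengths as $f$,
and so the same matrix $A$. This forces $v'=f$, a contradiction which proves the
claim.

Continuity at $(t,v)$ with $t<T(v)$ is the continuity of a flow, and continuity
for $v\in\F$ is the claim. Suppose finally that $t\ge T(v)>0$. Given a
neighborhood $U$ of $f=F_\infty(v)$, take $U'$ as in the claim, and choose
$t'<T(v)$ with $F_{t'}(v)\in U'$. For all $\tilde v$ near $v$ we have
$F_{t'}(\tilde v)\in U'$, and therefore $F_{t''}(\tilde v)\in U$ for every
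$t''\ge t'$.

Thus $F$ is a strong deformation retraction onto $\F$. It preserves the sublevel
sets of $\delta$, and these are contractible because $\F$ is.
\end{proof}

\end{document}
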